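\documentclass[a4paper]{article}
\usepackage{amssymb,amsthm}
\usepackage[leqno]{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}

\newcommand\norm[1]{\left\|#1\right\|}
\newcommand{\fra}{Fra\"iss\'e}
\DeclareMathOperator{\LIso}{LIso}
\newcommand\FFb{\mathbb{F}}
\newcommand\RRb{\mathbb{R}}

\title{Mazur's rotation problem for $\omega$-categorical Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a separable $\omega$-categorical Banach space whose linear isometries act transitively on the unit sphere is isomorphic to a Hilbert space. The same conclusion holds for transitive \fra\ spaces, for separable transitive spaces with a Roelcke precompact isometry group, and for micro-transitive spaces of any density. If in addition the norm is stable or the isometry group is amenable, then the space is isometric to a Hilbert space. We also obtain a new restriction on arbitrary separable transitive spaces, and show that only Hilbert spaces have rational models with the Hrushovski property.
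\end{abstract}

\section{Introduction}

This paper is about Banach spaces that are exactly, rather than approximately, homogeneous. Our main result, Theorem~\ref{th:main}, says that a separable transitive space is isomorphic to a Hilbert space whenever its isometry group acts cocompactly on pairs of unit vectors. This covers all $\omega$-categorical spaces and all \fra\ spaces. In particular, every separable ultrahomogeneous \fra\ space is isomorphic to a Hilbert space. The same proof applies to micro-transitive spaces. For stable norms, and for amenable isometry groups, the isomorphism can be improved to an isometry (Theorem~\ref{th:isometric}).

The motivation is Mazur's rotation problem, recorded in Banach's book \cite{Ba}: must a separable Banach space be a Hilbert space if its linear isometries act transitively on the unit sphere? It is customary to divide the problem in two (see \cite{FeRo} and the survey \cite{CFR}). The \emph{isomorphic} part asks whether such a space is isomorphic to a Hilbert space, and the \emph{isometric} part asks whether a transitive renorming of a Hilbert space is Euclidean. The multidimensional version of the problem, which assumes that all isometries between finite-dimensional subspaces extend, has led to the theory of \fra\ Banach spaces \cite{FLMT}.

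The standard approximately homogeneous spaces, namely $L_p[0,1]$ and the Gurarii space, are $\omega$-categorical \cite{BBHU,BYHe}, and apart from $L_2$ none of them is transitive. Ben Yaacov \cite{BY} found that their isometry groups can even fail to have any non-trivial transitive isometric action on a complete metric space. General positive results have been much weaker than the expected conclusion. Separable transitive spaces are smooth, by Mazur's theorem on points of differentiability \cite{Maz}. Superreflexive almost transitive spaces are uniformly convex and uniformly smooth \cite{Fi}. The closest earlier work is that of Cabello S\'anchez, Dantas, Kadets, Kim, Lee and Mart\'in \cite{CDKKLM}. They proved that micro-transitive spaces are uniformly convex and uniformly smooth, and left open whether such spaces are Hilbertian. We share with them the idea of transporting local properties of the norm by isometries close to the identity.

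Our starting point is the paper of Kurka and Malicki \cite{KuMa} on the rational Gurarii space. They exhibit a partial isometry that has no finite-dimensional extension, the reason being that an extension would send a non-smooth point to a smooth one. We use a second-order form of this obstruction. On every line, the second differences of a norm at scale $t$ are of order $t^2$ \emph{on average}. By the theorem of Effros, transitivity allows us to compare a given point with this average. Without any compactness, this already shows that the modulus of smoothness of a separable transitive space is either of power type $2$, or its order is attained on no finite-dimensional subspace (Theorem~\ref{th:general}).

Kurka and Malicki also suggest that some other rational model of the Gurarii space might be accessible to Sabok's method \cite{Sa}, which relies on the Hrushovski property. Proposition~\ref{pr:hrushovski} rules this out for all models whose norm takes values in the field of scalars.

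We do not solve Mazur's problem in full. The isomorphic part remains open when the action on pairs is not cocompact, and our isometric conclusion needs stability or amenability.

\section{Transitive spaces}

All Banach spaces are real and of dimension at least $2$. We write $B_X$ and $S_X$ for the unit ball and the unit sphere of $X$, and $\LIso(X)$ for the group of its surjective linear isometries, with the topology of pointwise convergence. This group is Polish if $X$ is separable. It acts diagonally on the powers $X^n$, which we equip with the maximum norm.

The space $X$ is \emph{transitive} if $S_X$ is a single orbit of $\LIso(X)$. It is \emph{ultrahomogeneous} if every linear isometry between finite-dimensional subspaces extends to an element of $\LIso(X)$. It is \emph{micro-transitive} if for every $\varepsilon>0$ there is $\delta>0$ such that, whenever $x,x'\in S_X$ and $\norm{x-x'}<\delta$, some $g\in\LIso(X)$ satisfies $gx=x'$ and $\norm{g-I}<\varepsilon$.

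A subset $Y\subseteq X^n$ is \emph{cocompact} if for every $r>0$ there is a finite $A\subseteq Y$ such that each point of $Y$ lies within distance $r$ of $\LIso(X)\cdot A$. Equivalently, $Y$ is totally bounded in the pseudometric
$$ d(p,q)=\inf\{\norm{gp-q}:g\in\LIso(X)\}. $$
We say that $X$ is \emph{cocompact on pairs} if $S_X\times S_X$ is cocompact.

A separable space is \emph{$\omega$-categorical} if it is the only separable model of its continuous first-order theory. By the Ryll-Nardzewski theorem for metric structures (see \cite{BBHU,BYTs}), this holds iff $(B_X)^n$ is cocompact for every $n$. The reader may take this as the definition. Following \cite{FLMT}, $X$ is \emph{\fra} if for all $k$ and $\varepsilon>0$ there is $\delta>0$ with the following property: for every $k$-dimensional $E\subseteq X$ and any two $(1+\delta)$-isometric embeddings $\phi,\psi\colon E\to X$, some $g\in\LIso(X)$ satisfies $\norm{g\phi-\psi}<\varepsilon$. A topological group $G$ is \emph{Roelcke precompact} if for every neighborhood $U$ of the identity there is a finite $F\subseteq G$ with $G=UFU$.

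\begin{fact}\label{fa:cocompact}
A separable transitive space $X$ is cocompact on pairs in each of the following cases:

(a) $X$ is $\omega$-categorical;

(b) $X$ is \fra;

(c) $\LIso(X)$ is Roelcke precompact.
\end{fact}

\begin{proof}
(a) A subset of a totally bounded set is totally bounded.

(b) Fix $r>0$ and $x_0\in S_X$. Let $(x,y)\in S_X\times S_X$. If the distance from $y$ to $\RRb x$ is less than $r/2$, then $(x,y)$ is within $r$ of $(x,x)$ or $(x,-x)$, hence of the orbit of $(x_0,x_0)$ or $(x_0,-x_0)$. For the remaining pairs, the norms $(a,b)\mapsto\norm{ax+by}$ form a relatively compact set of norms on $\RRb^2$. So for every $\delta>0$ there are finitely many of these pairs such that each of the others is the image of one of them under a $(1+\delta)$-isometric embedding. Apply the definition with $k=2$ and $\varepsilon=r$.

(c) Put $U=\{g:\norm{gx_0-x_0}<r\}$ and write $\LIso(X)=UFU$ with $F$ finite. Every orbit in $S_X\times S_X$ contains a pair $(x_0,ufu'x_0)$ with $u,u'\in U$ and $f\in F$. It therefore contains $(u^{-1}x_0,fu'x_0)$, which is within $r$ of $(x_0,fx_0)$.
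\end{proof}

We will use the following theorem of Effros \cite{Ef}.

\begin{theorem}\label{th:effros}
Let a Polish group $G$ act continuously and transitively on a Polish space $S$. Then $U\cdot x$ is a neighborhood of $x$, for every $x\in S$ and every neighborhood $U$ of the identity in $G$.
\end{theorem}

Call a pair $(x,y)\in S_X\times S_X$ \emph{$(\varepsilon,\delta)$-flexible} if for every $x'\in S_X$ with $\norm{x'-x}<\delta$ there is $g\in\LIso(X)$ such that
$$ gx=x' \quad\text{and}\quad \norm{gy-y}<\varepsilon. $$
We say that $X$ is \emph{uniformly transitive} if for every $\varepsilon>0$ there is $\delta>0$ such that all pairs are $(\varepsilon,\delta)$-flexible. Every micro-transitive space is uniformly transitive. Every uniformly transitive space is transitive, because its orbits are open in the connected set $S_X$.

\begin{proposition}\label{pr:flexible}
Let $X$ be separable and transitive, let $Y\subseteq S_X\times S_X$ be cocompact, and let $\varepsilon>0$. Then there is $\delta>0$ such that all pairs in $Y$ are $(\varepsilon,\delta)$-flexible. In particular, if $X$ is cocompact on pairs, then it is uniformly transitive.
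\end{proposition}

\begin{proof}
Let $O_\delta$ be the interior, in $S_X\times S_X$, of the set of $(\varepsilon,\delta)$-flexible pairs. These sets are $\LIso(X)$-invariant, and they increase as $\delta$ decreases.

We first check that they cover $S_X\times S_X$. Fix $(x_0,y_0)$, and put $U=\{g:\norm{gy_0-y_0}<\varepsilon/4\}$. By Theorem~\ref{th:effros}, there is $\delta>0$ such that $U\cdot x_0$ contains all unit vectors at distance less than $2\delta$ from $x_0$. Let $x,x',y\in S_X$ satisfy $\norm{x-x_0}<\delta$, $\norm{x'-x}<\delta$ and $\norm{y-y_0}<\varepsilon/4$. Write $x=ux_0$ and $x'=u'x_0$ with $u,u'\in U$, and put $g=u'u^{-1}$. Then $gx=x'$ and
$$ \norm{gy-y}\le 2\norm{y-y_0}+\norm{u^{-1}y_0-y_0}+\norm{u'y_0-y_0}<\varepsilon. $$
Thus $(x_0,y_0)\in O_\delta$.

Suppose now that for every $n$ there is $p_n\in Y\setminus O_{1/n}$. After passing to a subsequence, we have $d(p_n,p_{n+1})<2^{-n}$. We can then choose, one after another, points $q_n$ in the orbit of $p_n$ with $\norm{q_n-q_{n+1}}<2^{-n}$. Their limit belongs to some $O_\delta$. So, for large $n$, we get $q_n\in O_\delta\subseteq O_{1/n}$, and hence $p_n\in O_{1/n}$, a contradiction.
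\end{proof}

\section{Moduli of smoothness}

For $x,v\in X$, put
$$ \Delta(x,v)=\norm{x+v}+\norm{x-v}-2\norm{x}. $$
This function is non-negative, invariant under isometries, and positively homogeneous in $(x,v)$. It is convex and even in $v$, so $\Delta(x,tv)$ is non-decreasing in $t\ge0$. The \emph{modulus of smoothness} of $X$ is
$$ \rho_X(t)=\tfrac12\sup\{\Delta(x,ty):x,y\in S_X\}. $$
It is convex and satisfies $0\le\rho_X(t)\le t$. In particular,
\begin{equation}\label{eq:rho}
\rho_X(\lambda t)\le\lambda\rho_X(t),\qquad 0\le\lambda\le1.
\end{equation}
We call $X$ \emph{$2$-smooth} if $\rho_X(t)\le Kt^2$ for some $K$ and all $t>0$. The results collected below are classical.

\begin{fact}\label{fa:classical}
(a) If $X$ is $2$-smooth, then it is reflexive, each $x\in S_X$ has a unique norming functional $Jx\in S_{X^*}$, and $J\colon S_X\to S_{X^*}$ is uniformly continuous and onto.

(b) The unit ball of a reflexive space has a strongly exposed point.

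(c) If $X$ and $X^*$ are $2$-smooth, then there are $0<c\le C$ such that
\begin{equation}\label{eq:two}
2c\norm{v}^2\le\norm{x+v}^2+\norm{x-v}^2-2\norm{x}^2\le2C\norm{v}^2,\qquad x,v\in X,
\end{equation}
and $X$ is isomorphic to a Hilbert space.
\end{fact}

For (a) and (b), see \cite[Chapter 5 and Appendix A]{BeLi}. The inequalities in (c) are in \cite{BCL}. By induction on the number of summands, they imply that $X$ has type $2$ and cotype $2$, so Kwapie\'n's theorem \cite{Kw} gives the last assertion.

\begin{lemma}\label{le:dual}
Let $X$ be transitive and $2$-smooth. Then $X^*$ is transitive. If $X$ is uniformly transitive, then so is $X^*$.
\end{lemma}

\begin{proof}
For $g\in\LIso(X)$, put $\widehat g=(g^{-1})^*\in\LIso(X^*)$. Uniqueness of norming functionals gives $J(gx)=\widehat g(Jx)$. As $J$ is onto, $X^*$ is transitive.

Let $x_0$ be a strongly exposed point of $B_X$. The exposing functional is $Jx_0$, so for every $\delta>0$ there is $\gamma>0$ such that $(Jx_0)(x')>1-\gamma$ implies $\norm{x'-x_0}<\delta$, for $x'\in S_X$. By transitivity, the same $\gamma$ works with any $x\in S_X$ in place of $x_0$. Since $(Jx)(x')\ge1-\norm{Jx-Jx'}$, we obtain
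\begin{equation}\label{eq:inverse}
\norm{Jx-Jx'}<\gamma\quad\Longrightarrow\quad\norm{x-x'}<\delta,\qquad x,x'\in S_X.
\end{equation}

Assume that $X$ is uniformly transitive, and fix $\varepsilon>0$. Choose $\varepsilon'>0$ such that $\norm{y-y'}<\varepsilon'$ implies $\norm{Jy-Jy'}<\varepsilon$. Choose $\delta$ such that all pairs in $X$ are $(\varepsilon',\delta)$-flexible, and take $\gamma$ as in \eqref{eq:inverse}. If $x,x',y\in S_X$ and $\norm{Jx-Jx'}<\gamma$, then some $g\in\LIso(X)$ satisfies $gx=x'$ and $\norm{gy-y}<\varepsilon'$. Then $\widehat g(Jx)=Jx'$ and $\norm{\widehat g(Jy)-Jy}<\varepsilon$. Hence all pairs in $X^*$ are $(\varepsilon,\gamma)$-flexible.
\end{proof}

\section{Characterizations of Hilbert spaces}

\begin{theorem}\label{th:main}
Every uniformly transitive Banach space is isomorphic to a Hilbert space. In particular, $X$ is isomorphic to a Hilbert space in each of the following cases:

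(1) $X$ is separable, transitive and $\omega$-categorical;

(2) $X$ is separable, transitive and \fra;

(3) $X$ is separable and transitive, and $\LIso(X)$ is Roelcke precompact;

(4) $X$ is micro-transitive.
\end{theorem}

\begin{proof}
The estimate behind the theorem is Lemma~\ref{keylemma}, proved in the next section. It says that, for $\varepsilon\le1/2$ and $\delta\le1$, every $(\varepsilon,\delta)$-flexible pair $(x,y)$ satisfies
\begin{equation}\label{eq:key}
\tfrac12\Delta(x,ty)\le\frac{9t^2}{\delta}+\varepsilon\rho_X(t),\qquad t>0.
\end{equation}
Let $X$ be uniformly transitive, and choose $\delta\le1$ such that all pairs are $(1/2,\delta)$-flexible. Taking the supremum in \eqref{eq:key}, we get
$$ \rho_X(t)\le\frac{9t^2}{\delta}+\frac12\rho_X(t), $$
that is, $\rho_X(t)\le18t^2/\delta$. So $X$ is $2$-smooth. By Lemma~\ref{le:dual}, $X^*$ is uniformly transitive, and the same argument shows that $X^*$ is $2$-smooth. By Fact~\ref{fa:classical}(c), $X$ is isomorphic to a Hilbert space.

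In cases (1)--(3), the space is uniformly transitive by Fact~\ref{fa:cocompact} and Proposition~\ref{pr:flexible}. In case (4), this is immediate from the definitions.
\end{proof}

The next theorem makes no compactness assumption.

\begin{theorem}\label{th:general}
Let $X$ be a separable transitive Banach space.

(1) For every finite-dimensional $E\subseteq X$ and every $\varepsilon>0$, there is $K$ such that $\rho_E(t)\le Kt^2+\varepsilon\rho_X(t)$ for all $t>0$.

(2) Suppose that there are finite-dimensional $E\subseteq X$ and $F\subseteq X^*$, and a constant $M\ge1$, such that $\rho_X\le M\rho_E$ and $\rho_{X^*}\le M\rho_F$. Then $X$ is isomorphic to a Hilbert space.
\end{theorem}

\begin{proof}
(1) We may assume that $\varepsilon\le1/2$. Apply Proposition~\ref{pr:flexible} to the compact set $S_E\times S_E$, and use \eqref{eq:key}.

(2) Taking $\varepsilon=1/(2M)$ in (1), we get $\rho_X(t)\le MKt^2+\frac12\rho_X(t)$, so $X$ is $2$-smooth. Then $X$ is reflexive, so $X^*$ is separable, and $X^*$ is transitive by Lemma~\ref{le:dual}. For the same reason as $X$, it is $2$-smooth. Apply Fact~\ref{fa:classical}(c).
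\end{proof}

Since $\rho_X(t)\le t$, part (1) contains the classical fact that separable transitive spaces are smooth. It also shows that, for $1\le p<2$, a separable transitive space with $\rho_X(t)=O(t^p)$ contains no isometric copy of $\ell_p^2$.

We turn to the isometric part of the problem. For $x,y\in X$ and $t>0$, put
$$ H_t(x,y)=\frac{\norm{x+ty}^2+\norm{x-ty}^2-2\norm{x}^2}{2t^2}. $$

\begin{proposition}\label{pr:hessian}
Let $X$ be uniformly transitive. For every $y\in X$, the limit $h_x(y)=\lim_{t\to0}H_t(x,y)$ exists uniformly in $x\in S_X$. Each $h_x$ satisfies the parallelogram law, and $h_{gx}(gy)=h_x(y)$ for $g\in\LIso(X)$. Moreover, there are $0<c\le C$ such that
$$ c\norm{y}^2\le h_x(y)\le C\norm{y}^2,\qquad x\in S_X,\ y\in X, $$
and every $h_x$ is $9C$-Lipschitz on $2B_X$.
\end{proposition}

\begin{proof}
We saw that $X$ and $X^*$ are $2$-smooth, so \eqref{eq:two} holds. Hence $c\norm{y}^2\le H_t(x,y)\le C\norm{y}^2$ for all $x,y\in X$. The function $H_t(x,\cdot)$ is convex and takes values in $[0,9C]$ on $3B_X$, so it is $9C$-Lipschitz on $2B_X$. Also, $H_t(gx,gy)=H_t(x,y)$. These properties pass to the limit. It remains to prove uniform convergence and the parallelogram law. As $H_t(x,\lambda y)=\lambda^2H_{\lambda t}(x,y)$ for $\lambda>0$, it suffices to prove convergence for $y\in S_X$.

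Fix $0<\varepsilon<1$, choose $\delta\le\varepsilon$ such that all pairs are $(\varepsilon,\delta)$-flexible, and put $a=\delta/4$. Let $x,y\in S_X$ and $|\tau|\le a$. The number $\lambda=\norm{x+\tau y}$ satisfies $|\lambda-1|\le a$, and the unit vector $(x+\tau y)/\lambda$ is within $2a$ of $x$. So there is $g\in\LIso(X)$ with $\lambda gx=x+\tau y$ and $\norm{gy-y}<\varepsilon$. Then
$$ \lambda^2H_t(x,y)=H_t(x+\tau y,\lambda gy). $$
Since $\norm{\lambda gy-y}\le2\varepsilon$ and $|\lambda^2-1|\le\varepsilon$, it follows that
\begin{equation}\label{eq:near}
|H_t(x,y)-H_t(x+\tau y,y)|\le19C\varepsilon,\qquad |\tau|\le a,\ t>0.
\end{equation}

Put $\psi(\tau)=\norm{x+\tau y}^2$. By \eqref{eq:two}, both $\psi(\tau)$ and $C\tau^2-\psi(\tau)$ are convex, so $\psi$ has a $2C$-Lipschitz derivative. A change of variables gives
\begin{align*}
\frac1{2a}\int_{-a}^aH_t(x+\tau y,y)\,d\tau
=\frac1{4at^2}\int_0^t\Big[&\big(\psi(a+u)-\psi(a+u-t)\big)\\
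&-\big(\psi(-a+u)-\psi(-a+u-t)\big)\Big]du.
\end{align*}
The integrand on the right differs from $t(\psi'(a)-\psi'(-a))$ by at most $4Ct^2$. Together with \eqref{eq:near}, this yields
$$ \Big|H_t(x,y)-\frac{\psi'(a)-\psi'(-a)}{4a}\Big|\le19C\varepsilon+\frac{Ct}{a}. $$
Therefore $|H_t(x,y)-H_{t'}(x,y)|\le40C\varepsilon$ whenever $t,t'\le\varepsilon a$. As $a$ does not depend on $x$ or $y$, the convergence is uniform.

Uniform convergence implies that $h_x(y)$ is continuous in $x$. Given $x\in S_X$ and $y,y'\in X$, let $E$ be the span of $x,y,y'$. By Alexandrov's theorem \cite[Section 6.4]{EvGa}, the convex function $\norm{\cdot}^2$ on $E$ has a second-order Taylor expansion at almost every point. By homogeneity, the unit vectors $x'$ at which it has one are dense in $S_E$. For such $x'$, the restriction of $h_{x'}$ to $E$ is a quadratic form. Letting $x'\to x$, we obtain $h_x(y+y')+h_x(y-y')=2h_x(y)+2h_x(y')$.
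\end{proof}

Recall from \cite{KrMa} that the norm of $X$ is \emph{stable} if
$$ \lim_n\lim_m\norm{x_n+y_m}=\lim_m\lim_n\norm{x_n+y_m} $$
for all bounded sequences for which both sides exist. Subspaces of $L_p$, $1\le p<\infty$, have stable norms. A topological group $G$ is \emph{amenable} if there is a left-invariant mean on the space of those bounded $f\colon G\to\RRb$ for which $k\mapsto f(k^{-1}\cdot)$ is continuous into $\ell_\infty(G)$. The amenable case below uses the averaging argument of Day and Dixmier.

\begin{theorem}\label{th:isometric}
Let $X$ be uniformly transitive, for example as in one of the cases (1)--(4) of Theorem~\ref{th:main}. If the norm of $X$ is stable, or if $\LIso(X)$ is amenable, then $X$ is isometric to a Hilbert space.
\end{theorem}

\begin{proof}
Put $G=\LIso(X)$, fix $x_0\in S_X$, and define $f_y(g)=h_{gx_0}(y)$ for $y\in X$ and $g\in G$. Then
\begin{equation}\label{eq:translate}
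f_y(k^{-1}g)=f_{ky}(g),\qquad k,g\in G.
\end{equation}
We claim that all the functions $f_y$ lie in a space that carries a left-invariant mean $m$.

If $G$ is amenable, this follows from \eqref{eq:translate}, because $\norm{f_{ky}-f_y}_\infty\le9C\norm{ky-y}$ for $y\in S_X$.

If the norm is stable, consider $f(g)=\norm{gx_0+v}^2$ for a fixed $v\in X$. We have $f(g_nk_m)=\norm{k_mx_0+g_n^{-1}v}^2$, so $f$ is weakly almost periodic on the discrete group $G$, by Grothendieck's double limit criterion \cite{Gr}. By Proposition~\ref{pr:hessian}, each $f_y$ is a uniform limit of linear combinations of such functions, so it is weakly almost periodic too. The weakly almost periodic functions on any group carry an invariant mean, by the theorem of Ryll-Nardzewski \cite{RN}.

In either case, put $Q(y)=m(f_y)$. The function $Q$ is homogeneous of degree $2$, satisfies the parallelogram law, and is at least $c$ on $S_X$. By \eqref{eq:translate}, it is $G$-invariant, hence constant on $S_X$. So $Q$ is a positive multiple of $\norm{\cdot}^2$, and the norm satisfies the parallelogram law.
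\end{proof}

We end the section by returning to rational models. Let $\FFb$ be a subfield of $\RRb$. A class $\mathcal K$ of finite-dimensional normed spaces over $\FFb$ has the \emph{$n$-Hrushovski property} if any $n$ linear isometries between subspaces of some $A\in\mathcal K$ extend to surjective linear isometries of a single $B\in\mathcal K$ containing $A$. It is shown in \cite{KuMa} that polyhedral spaces fail this property already for $n=1$. For $n=3$, the argument that solves Mazur's problem in finite dimensions excludes every non-Euclidean class.

\begin{proposition}\label{pr:hrushovski}
Let $M$ be a dense $\FFb$-linear subspace of a Banach space $X$, and assume that the norm of $X$ takes values in $\FFb$ on $M$. If the class of spaces isometric to finite-dimensional subspaces of $M$ has the $3$-Hrushovski property, then $X$ is a Hilbert space.
\end{proposition}

\begin{proof}
Let $x,y\in M$ be such that the vectors $v_0=x$, $v_1=y$, $v_2=x+y$ and $v_3=x-y$ are non-zero. Let $A$ be their span over $\FFb$. The vectors $u_i=v_i/\norm{v_i}$ belong to $A$, and $u_0\mapsto u_i$, $i=1,2,3$, are three partial isometries of $A$. Extend them to isometries of a space $B$ from the class.

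The completion of $B$ is a finite-dimensional real normed space. Its isometry group is compact, so it preserves a positive definite quadratic form $q$, which we normalize by $q(u_0)=1$. Then $q(v_i)=\norm{v_i}^2$ for all $i$, whence
$$ \norm{x+y}^2+\norm{x-y}^2=2\norm{x}^2+2\norm{y}^2. $$
By density, this identity holds throughout $X$.
\end{proof}

\section{Key lemma}

It remains to prove the estimate \eqref{eq:key}. Neither separability nor transitivity is needed here.

\begin{lemma}\label{keylemma}
Let $X$ be a Banach space, let $0<\varepsilon\le1/2$ and $0<\delta\le1$, and let $(x,y)\in S_X\times S_X$ be $(\varepsilon,\delta)$-flexible. Then
$$ \tfrac12\Delta(x,ty)\le\frac{9t^2}{\delta}+\varepsilon\rho_X(t),\qquad t>0. $$
\end{lemma}

Fix $t>0$, and put $s=5t/2$ and $a=\delta/4$. We first find a point near $x$ at which the second difference in direction $y$ is small.

\begin{claim}\label{cl1}
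There is $\tau\in[-a,a]$ such that $\Delta(x+\tau y,sy)\le25t^2/\delta$.
\end{claim}

\begin{proof}
The function $\varphi(\tau)=\norm{x+\tau y}$ is $1$-Lipschitz, and
$$ \Delta(x+\tau y,sy)=\varphi(\tau+s)+\varphi(\tau-s)-2\varphi(\tau). $$
Consequently,
\begin{align*}
\int_{-a}^a\Delta(x+\tau y,sy)\,d\tau
=\int_0^s\Big[&\big(\varphi(a+u)-\varphi(a+u-s)\big)\\
&-\big(\varphi(-a+u)-\varphi(-a+u-s)\big)\Big]du\le2s^2.
\end{align*}
So, at some point of $[-a,a]$, the continuous integrand on the left is at most $s^2/a=25t^2/\delta$.
\end{proof}

Fix such a $\tau$, and put $\lambda=\norm{x+\tau y}$ and $x'=(x+\tau y)/\lambda$.

\begin{claim}\label{cl2}
We have $\norm{x'-x}<\delta$ and $\Delta(x',2ty)\le34t^2/\delta$.
\end{claim}

\begin{proof}
Since $|\lambda-1|\le a\le1/4$, we have $\norm{x'-x}\le|\lambda-1|+|\tau|\le2a<\delta$. We also have $1/\lambda\le4/3$ and $2\lambda t\le s$. By homogeneity and monotonicity of $\Delta$, and by Claim~\ref{cl1},
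$$ \Delta(x',2ty)=\frac1\lambda\Delta(x+\tau y,2\lambda ty)\le\frac43\Delta(x+\tau y,sy)\le\frac{100\,t^2}{3\delta}\le\frac{34t^2}{\delta}. \qedhere $$
\end{proof}

By flexibility, there is $g\in\LIso(X)$ with $gx=x'$ and $gy=y+z$, where $\norm{z}<\varepsilon$.

\begin{claim}\label{cl3}
$\Delta(x',2tz)\le4\varepsilon\rho_X(t)$.
\end{claim}

\begin{proof}
As $x'\in S_X$ and $\norm{2tz}\le2\varepsilon t$, we have $\Delta(x',2tz)\le2\rho_X(2\varepsilon t)$. Apply \eqref{eq:rho}, using that $2\varepsilon\le1$.
\end{proof}

Finally, $\Delta$ is invariant under $g$ and convex in the second variable, so Claims~\ref{cl2} and~\ref{cl3} give
$$ \Delta(x,ty)=\Delta(x',ty+tz)\le\tfrac12\Delta(x',2ty)+\tfrac12\Delta(x',2tz)\le\frac{17t^2}{\delta}+2\varepsilon\rho_X(t). $$
Dividing by $2$ proves Lemma~\ref{keylemma}.

\end{document}
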